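\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\OO}{\mathcal{O}(1)\,}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Hyperbolic Balance Laws with a Non Local Source:\\
Global Solutions without Dissipativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The global BV theory of general systems of balance laws requires a source that damps every characteristic family. We show that genuine nonlinearity can take the place of damping. For a large class of local and non local sources, an energy inequality yields a global semigroup of entropy solutions, provided the linearly degenerate families are damped and no three undamped families resonate. We prove the same for the full Euler equations driven by a non local force, although their entropy family is undamped and resonant. In particular, the non isentropic Euler--Poisson system without friction is globally well posed for small discontinuous data.

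\medskip
\noindent\textit{2020 Mathematics Subject Classification:} 35L65, 35L67, 35Q35.
\end{abstract}

\section{Introduction and Main Results}

We study the Cauchy problem for a system of $n$ balance laws
\begin{equation}\label{eq:BL}
\partial_t u+\partial_x f(u)=G(u)
\end{equation}
near the equilibrium $u=0$, where $G$ may be a non local operator. For data with small total variation, Colombo and Guerra proved well posedness for short times in~\cite{CG1}. In~\cite{CG2} they reached all times for $G(u)=g(u)+Q*u$, with $g$ diagonally dominant and $Q$ small; the case $Q=0$ goes back to~\cite{AG,DH}. For local sources, Dafermos replaced diagonal dominance by the Kawashima condition, for periodic data and for certain classes of decaying data, see~\cite{D06,D16,Dbook} and the account in~\cite{CZ}. In all these global results the source damps the waves of every family.

Many sources damp no family at all. The electrostatic force in a plasma, for instance, only exchanges energy between the fluid and the field. Here, global weak solutions are known for special systems of two equations: in BV for an isothermal gas~\cite{CP,PRV} and, without uniqueness, by compensated compactness for an isentropic gas, see e.g.~\cite{MN}. For small smooth localized data, see~\cite{GHZ}.

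Below we obtain global well posedness with no dissipativity of the source, and with no smallness of its non local part. Since waves may disperse, we measure the variation locally:
\[
\|u\|_*=\|u\|_{L^\infty}+\sup_{y\in\R}\tv(u;[y,y+1]),\qquad
\|u\|_{\ul}=\sup_{y\in\R}\int_y^{y+1}|u|\,dx .
\]
We assume throughout:
\begin{description}
\item[(F)] $f$ is smooth near $0$ and strictly hyperbolic, and each family is genuinely nonlinear or linearly degenerate.
\item[(G)] $G(u)=g(u,H(u))$, with $g$ smooth and $g(0,0)=0$. The operator $H$ maps a neighborhood of $0$ in $L^\infty(\R;\R^n)$ into $L^\infty(\R;\R^d)$, commutes with translations, and $H(0)=0$. There are $q\in L^1(\R)$ and, for every $\theta>0$, a constant $C_\theta$ such that
\[
|H(u)-H(\tilde u)|\le q*|u-\tilde u|,\qquad
\|H(u)\|_*\le\theta\|u\|_*+C_\theta\|u\|_{\ul}.
\]
\end{description}
Every $H(u)=Q*b(u)$, with $Q\in L^1$, $b$ smooth and $b(0)=0$, is admissible: split $Q$ into a $C^1_c$ kernel and a kernel small in $L^1$.

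Let $\lambda_i$ be the eigenvalues of $Df$, let $r_i,l_i$ be dual bases of right and left eigenvectors, and set
\[
M_{ij}=l_i(0)\,D_ug(0,0)\,r_j(0).
\]
The $i$-th family is \emph{damped} if $M_{ii}<0$ and \emph{undamped} if $M_{ii}=0$. We treat two alternative situations.
\begin{description}
\item[(D)] Each family is either damped, or undamped and genuinely nonlinear. If $i,j,k$ are three distinct undamped families, then the Lie bracket $[r_j,r_k]$ satisfies $l_i\cdot[r_j,r_k]=0$ at $u=0$.
\item[(L)] \eqref{eq:BL} is the full system of gas dynamics in Lagrangian coordinates
\begin{equation}\label{eq:Euler}
\partial_t\tau-\partial_xv=0,\quad
\partial_tv+\partial_xp=H,\quad
\partial_t\big(e+\tfrac12v^2\big)+\partial_x(pv)=vH,
\end{equation}
$u$ being the deviation of $(\tau,v,e+v^2/2)$ from a state at rest with $\tau=1$. The internal energy $e(\tau,s)$ is smooth with positive definite Hessian, $\partial_se>0$, $p=-\partial_\tau e$ and $\partial_\tau^2p\ne0$. The force $H=H(u)$ satisfies $\|\partial_xH(u)\|_{L^\infty}\le C\|u\|_{L^\infty}$.
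\end{description}

Let $S$ be the Standard Riemann Semigroup of $f$, see~\cite{B}. By finite propagation speed, $S_hu$ is defined for small $h$ whenever $\|u\|_*\le\delta_o$, for a small fixed $\delta_o$. A \emph{solution} to~\eqref{eq:BL} on $[0,T]$ is a map $t\mapsto u(t)$, Lipschitz in $\|\cdot\|_{\ul}$, with $\|u(t)\|_*\le\delta_o$ and such that for all $t<T$
\begin{equation}\label{eq:tg}
\lim_{h\to0+}\frac1h\Big(u(t+h)-S_hu(t)-h\,G(u(t))\Big)=0\quad\text{in }L^1_{\rm loc}.
\end{equation}
This is the tangency condition of~\cite{CG1,CG2}. Let $\X$ be either $\R$ or a circle $\R/\Lambda\mathbb Z$; functions on the circle are viewed as periodic functions on $\R$. In place of dissipativity we require an energy inequality.
\begin{description}
\item[(E)] $f$ has an entropy $\eta$ with $\eta(0)=0$, $D\eta(0)=0$, $D^2\eta(0)>0$, such that all small solutions with values in $(L^1\cap BV)(\X)$ satisfy, with $C$ independent of $T$,
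\[
\int_0^T\!\!\int_{\X}D\eta(u)\,G(u)\,dx\,dt\le C\,\|u(0)\|_{L^2(\X)}^2 .
\]
\end{description}

\begin{theorem}\label{thm:main}
Let \textbf{(F)}, \textbf{(G)}, \textbf{(E)} hold, together with either \textbf{(D)} or \textbf{(L)}. Then for every small $\delta>0$ there exist positive $\eps,L$, a domain $\mathcal D\subset(L^1\cap BV)(\X)$ and a semigroup $P\colon[0,+\infty[\,\times\mathcal D\to\mathcal D$ such that:
\begin{enumerate}
\item[(1)] $\mathcal D$ contains all $u\in(L^1\cap BV)(\X)$ with $\|u\|_{L^2}+\|u\|_*\le\eps$, and all $u\in\mathcal D$ satisfy $\|u\|_{L^2}+\|u\|_*\le\delta$;
\item[(2)] for $u_o\in\mathcal D$, the map $t\mapsto P_tu_o$ is the unique solution to~\eqref{eq:BL} with datum $u_o$, and it is a weak entropy solution;
\item[(3)] for $u,\tilde u\in\mathcal D$ and $t\ge0$,
\[
\|P_tu-P_t\tilde u\|_{L^1}\le Le^{Lt}\|u-\tilde u\|_{L^1},\qquad
\tv(P_tu)\le Le^{Lt}\,\tv(u).
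\]
\end{enumerate}
\end{theorem}

By~(1), the amplitude and the local variation stay small uniformly in time. On the line, the $L^1$ norm and the total variation of the datum may be arbitrarily large. Theorem~\ref{thm:main} follows from a continuation principle, which needs neither~\textbf{(E)} nor any decay at infinity.

\begin{theorem}\label{thm:cont}
Let \textbf{(F)}, \textbf{(G)} hold, together with either \textbf{(D)} or \textbf{(L)}. For every $\delta>0$ there is $\eps>0$, independent of $T$, such that every solution on $[0,T]$ with
\[
\|u(0)\|_*\le\eps\qquad\text{and}\qquad\sup_{t\in[0,T]}\|u(t)\|_{\ul}\le\eps
\]
satisfies $\|u(t)\|_*\le\delta$ for all $t\in[0,T]$.
\end{theorem}

Our main application is the non isentropic Euler--Poisson system, for which we know of no earlier global result allowing shocks in the absence of friction. Below, $\langle\cdot\rangle$ is the mean over the circle.

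\begin{corollary}\label{cor:EP}
Let $e$ be as in~\textbf{(L)}. The conclusions of Theorem~\ref{thm:main} hold for~\eqref{eq:Euler} in the following cases:
\begin{enumerate}
\item[(a)] ions with Boltzmann electrons, on the line or on a circle:
\[
\partial_x\phi=-\tau H,\qquad\partial_xH=1-\tau\exp\phi;
\]
\item[(b)] electrons in a neutralizing background, on a circle:
\[
\partial_xH=\langle\tau\rangle-\tau,\qquad\langle H\rangle=0 .
\]
\end{enumerate}
\end{corollary}

Condition~\textbf{(E)} holds in particular when $\int_{\X}D\eta(u)G(u)\,dx\le0$ for all small $u$. Testing this inequality on small multiples of $r_i(0)$ supported in a shrinking interval gives $M_{ii}\le0$, because $r_i(0)^TD^2\eta(0)$ is a positive multiple of $l_i(0)$. Thus, \emph{for two genuinely nonlinear equations it is enough that the source does not increase the total entropy}. An example with no damping is $G(u)=Q*D\eta(u)^T$, for any matrix kernel $Q\in L^1$ with $Q(-x)=-Q(x)^T$. For larger $n$, the bracket condition in~\textbf{(D)} excludes three wave resonances~\cite{MR} among undamped families. It is void if at most two families are undamped, and it holds if $f$ is a product of $2\times2$ fluxes, as in isentropic multifluid models. We do not know to what extent it is necessary.

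Genuine nonlinearity cannot be dropped from~\textbf{(D)}. The scalar linear equation $\partial_tu=Q*u$, with $Q(x)=e^{-|x|}\operatorname{sgn}x$, satisfies \textbf{(F)}, \textbf{(G)} and~\textbf{(E)}. Take a Schwartz function $\varphi$ with $\|\varphi\|_{L^2}$ small and $\|\varphi\|_*$ large. The data $\exp(-t\,Q*)\varphi$ have the same $L^2$ norm as $\varphi$ and, by stationary phase, tend to $0$ in $W^{1,\infty}$ as $t\to+\infty$. Hence~(1) fails.

The mechanism we exploit is the spreading of rarefactions, used by Glimm and Lax~\cite{GL} for two conservation laws. Estimates on positive waves for larger systems are in~\cite{BC,GG}, and a comparison with Burgers' equation is in~\cite{BY}. The closest precedent known to us is~\cite{QX2}, where uniform BV bounds are proved for the asymptotic equations of~\cite{MR}, two Burgers equations coupled by convolutions. For the exact Euler equations without force and periodic data of size $\eps$, the paper~\cite{QX1} reaches times of order $\eps^{-2}$. Our treatment of the off diagonal entries of $M$ is a version, along characteristics, of Dafermos' redistribution of damping~\cite{D06}. The bookkeeping of waves by paths is in the spirit of~\cite{Liu,TY}.

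\section{Outline of the Proof}\label{sec:out}

This section states the intermediate results. Their proofs are in Section~\ref{sec:tech}.

Replacing $u(t,x)$ by $u(\alpha t,\alpha x)$, with $\alpha>0$ small, turns~\eqref{eq:BL} into
\begin{equation}\label{eq:resc}
\partial_tu+\partial_xf(u)=\alpha\,g(u,H(u)).
\end{equation}
The rescaled $H$ still satisfies~\textbf{(G)}, with the same $\|q\|_{L^1}$ and, in case~\textbf{(L)}, with the same $C$. All norms change into equivalent ones, so from now on we work with~\eqref{eq:resc}. The symbol $\mathcal O(1)$ denotes quantities bounded independently of $\alpha$ and of the solution. We fix $\hat\lambda$ strictly larger than the moduli of all wave speeds.

\begin{proposition}\label{prop:loc}
If $\alpha$ and $\|u_o\|_*$ are small, then~\eqref{eq:resc} has a unique solution on $[0,1]$ with datum $u_o$. It is a weak entropy solution, it is periodic if $u_o$ is, and
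\[
\|u(t)\|_*+\|H(u(t))\|_*\le\OO\|u_o\|_*,\qquad
\|u(t)-\tilde u(t)\|\le\OO\|u_o-\tilde u_o\| ,
\]
where the last norm is either $\|\cdot\|_{\ul}$ or that of $L^1(\X)$.
\end{proposition}

Normalize the eigenvectors so that $\gamma_i=D\lambda_i(0)r_i(0)$ equals $1$ in the genuinely nonlinear families, and
\begin{equation}\label{eq:norm}
l_i\cdot[r_i,r_j]=0\quad\text{at }u=0,\qquad\text{for all }i\ne j .
\end{equation}
This is achieved by multiplying each $r_i$ by the exponential of a suitable linear form. In case~\textbf{(L)} we take $Ds\,r_2\equiv1$, which gives $l_2=Ds$ and~\eqref{eq:norm} for $i=2$.

Next choose coordinates $z_i(u)$ with $z_i(0)=0$ and $Dz_i(0)=l_i(0)$, and a set of families $\I$. In case~\textbf{(D)}, $z_i=l_i(0)\cdot u$ and $\I$ is the set of undamped families. In case~\textbf{(L)}, $z_2$ is $s$ up to a constant, $z_1$ and $z_3$ are affine functions of $(v,p)$, and $\I=\{1,3\}$; note that here $M=0$.

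For a solution on $[0,1]$, let $w=H(u)$ and
\begin{gather*}
V=\|u_o\|_*,\qquad V'=\sum_{j\notin\I}\sup_y\tv\big(z_j(u_o);[y,y+1]\big),\\
\omega=\sup_{t\in[0,1]}\big(\|u(t)\|_{\ul}+\|w(t)\|_*\big),\qquad
A=\|u_o\|_{L^\infty}+V^2+\omega,\\
\Err_i=AV+\omega+
\begin{cases}V(V'+\alpha V)&\text{if }i\in\I,\\ V^2&\text{if }i\notin\I.\end{cases}
\end{gather*}
Let $\Gamma_i$ be the graph of $z_i(u_o)$, completed by vertical segments at the jumps and oriented from left to right. The differentials of its two coordinates are non atomic measures on $\Gamma_i$, denoted $\Leb$ and $\mu$. Their projections on $\R$ are the Lebesgue measure, also denoted $\Leb$, and the derivative $D_xz_i(u_o)$.

The first lemma says that over a unit time each family evolves almost like a scalar Burgers equation.

\begin{lemma}\label{lem:Burgers}
For each $i$ there are a non decreasing map $X\colon\Gamma_i\to\R$ and measures $R,R'$ on $\R$ such that
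\begin{equation}\label{eq:push}
D_xz_i(u(1))=a_i\,X_\#\mu+R,\qquad\Leb=X_\#(\Leb+b_i\,\mu)+R',
\end{equation}
where $a_i=\exp(\alpha M_{ii})$ and $b_i=\gamma_i\int_0^1\exp(\alpha M_{ii}t)\,dt$. Moreover,
\[
|X(x,z)-x-\lambda_i(0)|\le\OO A,\qquad\sup_y\rho([y,y+1])\le\OO\Err_i,
\]
where $\rho=|R|+|R'|$.
\end{lemma}

Fix a Lipschitz function $\psi$ with $\chi_{[-1,1]}\le\psi\le\chi_{[-2,2]}$. For $\kappa\ge0$, the \emph{excess} of the $i$-waves over the slope $\kappa$ is
\[
E_i^\kappa(u)=\sup_{y\in\R}\int\psi(x-y)\,d\big(D_xz_i(u)-\kappa\Leb\big)^+ .
\]
On this functional, genuine nonlinearity acts as a linear damping of rate $\kappa$.

\begin{lemma}\label{lem:excess}
The following estimates hold:
\begin{align*}
E_i^\kappa(u(1))&\le(1-\kappa)\,E_i^\kappa(u_o)+\OO\Err_i&&\text{if }i\in\I\text{ and }0\le\kappa\le1/2,\\
E_i^0(u(1))&\le a_i\,E_i^0(u_o)+\OO\Err_i&&\text{if the $i$-th family is damped.}
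\end{align*}
\end{lemma}

In case~\textbf{(D)} this leads to an invariant domain. In case~\textbf{(L)} nothing reduces the variation of $s$, which is created by shocks and accumulates for an infinite time. We have to bound it \emph{linearly} by the entropy production, which is cubic in the shock strengths. To this aim, write $\|c_k\|_3=(\sum_k|c_k|^3)^{1/3}$, and for a signed measure $\nu$ and an interval $I$ let
\[
[\nu]_I=\sup\big\|\big(\nu(J_k)\big)^+\big\|_3 ,
\]
the supremum being over finite families of disjoint intervals $J_k\subseteq I$, points included. This functional is non decreasing and sublinear in $\nu$. Given $K>0$, set
\[
N_I(u)=\sum_{i=1,3}\big[\,|D_xz_i(u)|-7K\Leb\,\big]_I .
\]

\begin{lemma}\label{lem:cubic}
Let \textbf{(L)} hold. There is $K\in\,]0,1/4]$, depending only on $f$, with the following property. Let $V$ be small, let $I$ be an interval of length $2$ and $I^*$ its $(\hat\lambda+2)$-neighborhood. Then the measures $\rho$ of the families $1$ and $3$ satisfy
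\begin{equation}\label{eq:rho}
\big[\rho-\OO V\Leb\big]_I\le\OO V\,N_{I^*}(u_o),
\end{equation}
and for all $t\in[0,1]$
\begin{equation}\label{eq:s}
\tv\big(s(t)-s(0);I\big)\le\OO N_{I^*}(u_o)^3 .
\end{equation}
\end{lemma}

Steep rarefactions flatten forward in time, while steep compressions flatten backward in time unless they are shocks. Combining these two facts, we sum~\eqref{eq:s} over all times.

\begin{proposition}\label{prop:entropy}
Let \textbf{(L)} hold and let $u$ be a solution on $[0,T]$ with $\|u(t)\|_*\le\bar V$ for all $t$. If $\bar V$ is small, then uniformly in $T$ and $y$
\[
\tv\big(s(T)-s(0);[y,y+1]\big)\le\OO\big(\bar V^3+\|u(0)\|_{\ul}+\|u(T)\|_{\ul}\big).
\]
\end{proposition}

\section{Technical Details}\label{sec:tech}

A \emph{trapezoid} is a set $\T=\{(t,x)\colon0\le t\le1,\ \mathrm{dist}(x,I)\le\hat\lambda(1-t)\}$ whose top $I$ is an interval of length at most $4$.

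\begin{proof}[Proof of Proposition~\ref{prop:loc}]
We use the following result, see~\cite[Theorem~1.2, \S\,2.4 and \S\,3.3]{CG1}. Let $\hat G(t,u)\in L^1$ be defined for $u\in L^1$ of small total variation, be $L^1$-Lipschitz in $(t,u)$ and satisfy $\tv(\hat G(t,u))\le L_2\tv(u)+L_3$. Then, for short times and data of small variation, the balance law with source $\hat G$ generates an $L^1$-Lipschitz process. Its orbits are weak entropy solutions, are tangent to $S_hu+h\hat G(t,u)$, and are the limits of the fractional step approximations. All constants are determined by $f$ and by the bounds on $\hat G$.

Let $\tn w$ be the sum of $\sup_t\|w(t)\|_*$ and of the Lipschitz constant of $t\mapsto w(t)$ in $\|\cdot\|_{\ul}$. For a given $w$ with $\tn w$ small, consider
\begin{equation}\label{eq:frozen}
\partial_tu+\partial_xf(u)=\alpha\,g(u,w(t,x)),\qquad t\in[0,1].
\end{equation}
Cut $u_o$ and $w$ off outside the base of a trapezoid. In the original variables this is a problem of the type above on the time interval $[0,\alpha]$, so it can be solved if $\alpha$ is small. The fractional step approximations propagate with speed less than $\hat\lambda$, hence the solutions on different trapezoids patch together. A step of length $h$ increases the Glimm functional by at most $\OO h\alpha(\tv(u)+\tv(w))$. Together with the equation, this gives
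\[
\tn u\le\OO\big(\|u_o\|_*+\alpha\tn w\big).
\]
Let $\tilde u$ be any solution, in the sense of~\eqref{eq:tg}, to~\eqref{eq:frozen} with $\tilde w$ in place of $w$. The error formula~\cite[Theorem~2.9]{B}, on a trapezoid $\T$ with top $I$ and base $I_0$, yields
\begin{equation}\label{eq:lip}
\int_I|u(t)-\tilde u(t)|\,dx\le\OO\Big(\int_{I_0}|u_o-\tilde u_o|\,dx+\alpha\iint_{\T}|w-\tilde w|\,dx\,dt\Big).
\end{equation}
By~\textbf{(G)}, $H$ has Lipschitz constant $\mathcal O(1)$ in $\|\cdot\|_{\ul}$, $L^1(\X)$ and $L^\infty$. Comparing $u$ with its translates we also get $\tn{H(u)}\le\OO\tn u$. So, for small $\alpha$, the map $w\mapsto H(u)$ preserves a ball $\tn w\le\OO\|u_o\|_*$ and is there a contraction for $\sup_t\|\cdot\|_{\ul}$. Its fixed point gives the solution. Uniqueness, hence periodicity, and the estimate in $\|\cdot\|_{\ul}$ follow from~\eqref{eq:lip}. For the estimate in $L^1(\X)$, apply~\eqref{eq:lip} to the Picard iterates and sum over unit intervals.
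\end{proof}

\subsection{Fronts, Births and Strips}

Fix a solution $u$ on $[0,1]$ with $V>0$, and regard it as the solution to~\eqref{eq:frozen} with $w=H(u)$. We approximate it by piecewise constant functions $u^h$, along a sequence of time steps $h\to0$. The symbol $o(1)$ refers to this limit.

The datum is obtained by mollifying $z(u_o)$ and sampling it on a grid so fine that its variation on each cell is at most $h^2$. Between the times $mh$ we use wave front tracking as in~\cite[Chapter~7]{B}. At the times $mh$ we replace $u^h$ by $u^h+h\alpha\,g(u^h,w^h)$ and solve all jumps with the accurate Riemann solver. Here $w^h$ samples $w(mh,\cdot)$ on a grid of mesh at most $h^2$ that avoids the fronts. Both the datum and $w^h$ are cut off outside an interval that invades $\R$. The Glimm estimates hold in each trapezoid, so the construction can be carried out, with finitely many fronts.

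Choosing the front tracking parameters after $h$, we arrange the following.
\begin{itemize}
\item $u^h(t)\to u(t)$ in $L^1_{\rm loc}$, uniformly in $t$.
\item The size of each rarefaction front and the errors in the speeds are at most $h^2$. In each time step the non physical fronts, each counted with its largest size, have total size at most $h^2$.
\item Fronts interact two at a time, and an existing rarefaction front is never split. At the times $mh$, this is ensured by letting the splitting threshold increase from step to step.
\item In case~\textbf{(L)}, the $2$-fronts are exactly vertical.
\end{itemize}

The $i$-th Lax curve is parametrized so as to have a second order contact with the flow of $r_i$. A \emph{vertex} is an interaction point, or a jump point at one of the times $mh$. If some $i$-front enters a vertex, then at most one leaves it. The outgoing $i$-size minus the sum of the incoming $i$-sizes is then called an \emph{$i$-birth}, and is attached to these fronts. If no $i$-front enters, as happens at $t=0$, the size of each outgoing $i$-front is an $i$-birth, attached to that front.

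Let $A^h=\sup|u^h|+\sup|w^h|$. When a $j$-front of size $\sigma'$ meets a $k$-front of size $\sigma''$, the $i$-births have total modulus at most
\begin{equation}\label{eq:int}
\begin{cases}
\big(|l_i\cdot[r_j,r_k](0)|+\OO A^h\big)\,|\sigma'\sigma''|&\text{if }j\ne k,\\
\OO|\sigma'\sigma''|\,(|\sigma'|+|\sigma''|)&\text{if }j=k,
\end{cases}
\end{equation}
see~\cite[\S\,9.9]{Dbook} and~\cite[Lemma~7.2]{B}. The simplified solver produces no births. At a time $mh$, the $i$-births at a $j$-front of size $\sigma$ add up to
\begin{equation}\label{eq:step}
h\alpha\,\sigma\big(M_{ij}+\OO(A^h+h)\big).
\end{equation}
Indeed, as in~\cite[Lemma~3.1]{CG2}, they are given by a $C^{2,1}$ function that vanishes for $h\alpha=0$ and for $\sigma=0$, and whose mixed derivative at the origin is $M_{ij}$. A jump $\Delta w^h$ produces births of size $\OO h\alpha|\Delta w^h|$. The births that come from non physical fronts have total size $\OO h$.

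Hence, in a trapezoid, $\sum|\sigma'\sigma''|=\OO V^2$, the births at positive times have total modulus $\OO(V^2+\alpha V)$, and all births have total modulus $\OO V$.

Since fronts merge but never split, each birth has a unique forward \emph{path} along fronts of its family, which ends if a complete cancellation occurs. The size of a front is the sum of the births whose paths contain it. Two paths cross, or merge, at most once. Consequently, if two collections of fronts carry births of total modulus $m'$ and $m''$, their mutual interactions satisfy
\begin{equation}\label{eq:pairs}
\sum|\sigma'\sigma''|\le m'm'' .
\end{equation}

We now define approximate backward characteristics of the $i$-th family. The fronts and the horizontal lines through the vertices cut $[0,1]\times\R$ into cells where $u^h$ is constant. In each cell let $c(t,\cdot)$ interpolate linearly between $\lambda_i(u^h)-Ch^2$ on the left side and $\lambda_i(u^h)+Ch^2$ on the right side; in unbounded cells let $c$ be constant. For a suitable $C$, every $i$-front $x=y(t)$ satisfies $c(t,y-)>\dot y>c(t,y+)$, while all other fronts are uniformly transversal to $c$.

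A backward solution of $\dot\xi=c(t,\xi)$ is therefore repelled by the $i$-fronts. It can run into a vertex only if no $i$-front leaves that vertex, or if it arrives between two $i$-fronts of a newly born fan. When this happens, we continue it as the limit of the solutions that pass to the left of the vertex. The resulting \emph{$i$-curves} satisfy $\dot\xi=\lambda_i(u^h)+\OO h^2$. They may merge, but they cross neither each other nor the $i$-paths.

Let $J$ be a segment transversal to the $i$-curves, with endpoints off the fronts. The \emph{$i$-strip} $\Sigma$ of $J$ is the region bounded by $J$, by $t=0$ and by the $i$-curves issuing from the endpoints of $J$. An $i$-birth belongs to $\Sigma$ if the fronts to which it is attached start or end inside $\Sigma$. Thus the fronts of a fan born on the boundary may belong to different strips, but no birth is shared by non overlapping strips. The \emph{input} of $\Sigma$ is the total modulus of its $i$-births, and its \emph{width} $W$ is the largest length of its horizontal sections.

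A path of another family crosses an $i$-curve at most once, and spends a time $\OO W$ in $\Sigma$. So the fronts of the other families met by an $i$-curve have total size $\OO V$, and
\begin{equation}\label{eq:transv}
\int\Big(\text{total size at time $t$ of the $j$-fronts in $\Sigma$, $j\ne i$}\Big)dt\le\OO VW .
\end{equation}

\begin{lemma}\label{lem:amp}
For small $h$, $A^h\le\OO A$. Consequently, across a $k$-front of size $\sigma$ the jump of $z_j$ is
\begin{equation}\label{eq:jump}
\delta_{jk}\,\sigma+\OO A\,|\sigma| .
\end{equation}
\end{lemma}

\begin{proof}
Follow $z_i(u^h)$ along an $i$-curve down to $t=0$. Crossing fronts of other families changes it by $\OO(A^hV+h)$ in total. Passing through fans born at interactions changes it by $\OO V^2$. Each time step, including the fan possibly met at that time, changes it by $\OO(h\alpha A^h+h^2)$. Hence
\[
A^h\le\OO\big(\|u_o\|_{L^\infty}+\omega+V^2+h+(V+\alpha)A^h\big),
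\]
and the last term is absorbed. Formula~\eqref{eq:jump} follows from $Dz_j(0)=l_j(0)$.
\end{proof}

\subsection{The Comparison with Burgers' Equation}

\begin{proof}[Proof of Lemma~\ref{lem:Burgers}]
Along a subsequence, all but countably many $x$ are such that $u^h(1,x)\to u(1,x)$ and $(1,x)$ lies on no front. Fix such points $x_0<\dots<x_r$ in an interval of length $2$. Let $\xi_k$ be the $i$-curve from $(1,x_k)$, and $I_k(t)=[\xi_{k-1}(t),\xi_k(t)]$. For a smooth function $\chi$ of the state, let $\Delta_k\chi(t)$ be the increment of $\chi(u^h(t,\cdot))$ over $I_k(t)$. We write $\varphi_k\simeq\tilde\varphi_k$ if, apart from finitely many times,
\[
\sum_k|\varphi_k(t)-\tilde\varphi_k(t)|\le\OO\Err_i+o(1)
\]
uniformly in $t$. Only the term $o(1)$ may depend on $r$. If $D\chi(0)=0$, then $\Delta_k\chi\simeq0$ by Lemma~\ref{lem:amp}, because $AV\le\Err_i$.

\emph{Step 1: the other families.} Let $j\ne i$. Multiply the equation by $l_j(0)$ and integrate it between $\xi_{k-1}$ and $\xi_k$, from $0$ to $t$. The Rankine--Hugoniot errors are $o(1)$. The integrals of $u^h$ over $I_k(0)$ and $I_k(t)$, and those of the source, have moduli adding up to $\OO\omega+o(1)$. What remains is $\int_0^t\Delta_k\chi\simeq0$, where
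\[
\chi(u)=l_j(0)\cdot\big(f(u)-\lambda_i(u)\,u\big),\qquad D\chi(0)=\big(\lambda_j(0)-\lambda_i(0)\big)\,l_j(0).
\]
By strict hyperbolicity,
\begin{equation}\label{eq:other}
\int_0^t\Delta_kz_j\,dt'\simeq0\qquad\text{for }j\ne i .
\end{equation}

\emph{Step 2: the balance of the $i$-waves.} By~\eqref{eq:jump}, up to $\simeq$, the difference $\Delta_kz_i(t)-\Delta_kz_i(0)$ is the sum of the $i$-births of the $k$-th strip during $]0,t]$.

The births at interactions have total modulus $\OO\Err_i$. This is clear if $i\notin\I$. If $i\in\I$, then by~\eqref{eq:norm} and by the choice of $\I$ the bracket term in~\eqref{eq:int} vanishes, unless one of the incoming families is outside $\I$. The births of these families have total modulus $\OO(V'+AV+V^2+\alpha V)$. By~\eqref{eq:pairs} their interactions contribute at most $\OO V$ times this quantity, hence $\OO\Err_i$. All other terms in~\eqref{eq:int} add up to $\OO AV^2$.

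By~\eqref{eq:step} and~\eqref{eq:jump}, the births at time $mh$ in the $k$-th strip add up to $h\alpha\sum_jM_{ij}\Delta_kz_j(mh-)$, with errors whose sum over $k$ and $m$ is $\OO(AV+\omega)+o(1)$. Here we included the fronts of other families that lie on some $\xi_k$ at a time $mh$; they contribute $\OO hV$ for each $k$. Since $u^h$ has variation $\OO V$ along each $\xi_k$, the sum over $m$ differs from the corresponding integral by $o(1)$. Using~\eqref{eq:other},
\[
\Delta_kz_i(t)\simeq\Delta_kz_i(0)+\alpha M_{ii}\int_0^t\Delta_kz_i\,dt' .
\]
Solving this linear equation gives
\begin{equation}\label{eq:amp}
\Delta_kz_i(t)\simeq\exp(\alpha M_{ii}t)\,\Delta_kz_i(0).
\end{equation}

\emph{Step 3: the lengths.} We have $\frac{d}{dt}|I_k|=\Delta_k\lambda_i+o(1)$ and $\Delta_k\lambda_i\simeq\sum_jD\lambda_i(0)r_j(0)\,\Delta_kz_j$. By~\eqref{eq:other} and~\eqref{eq:amp},
\begin{equation}\label{eq:len}
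x_k-x_{k-1}\simeq|I_k(0)|+b_i\,\Delta_kz_i(0).
\end{equation}

\emph{Step 4: the limit.} Let $Y^h(x)$ be the foot of the $i$-curve from $(1,x)$, and $Z^h(x)=z_i(u^h(0,Y^h(x)))$. The maps $Y^h$ are non decreasing and $|x-Y^h(x)-\lambda_i(0)|\le\OO A$. By Helly's theorem we may assume $(Y^h,Z^h)\to(Y,Z)$ pointwise. In a small neighborhood of any point, the mollification of $z_i(u_o)$ is monotone up to a small error. Therefore $(Y,Z)$ is a non decreasing map into $\Gamma_i$.

Let $X$ be its generalized inverse, which then satisfies the required bound. As $\Leb$ and $\mu$ have no atoms on $\Gamma_i$, we have $X_\#\Leb=D_xY$ and $X_\#\mu=D_xZ$. So~\eqref{eq:push} holds with
\[
R=D_x\big(z_i(u(1))-a_iZ\big),\qquad R'=D_x(x-Y-b_iZ).
\]
Letting $h\to0$ in~\eqref{eq:amp}--\eqref{eq:len} and taking the supremum over the points $x_k$, we obtain the bound on $\rho$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:excess}]
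If $i\in\I$, then $a_i=b_i=1$ and~\eqref{eq:push} gives
\[
D_xz_i(u(1))-\kappa\Leb=X_\#\big((1-\kappa)\mu-\kappa\Leb\big)+R-\kappa R' .
\]
Hence
\begin{equation}\label{eq:plus}
\big(D_xz_i(u(1))-\kappa\Leb\big)^+\le(1-\kappa)\,X_\#(\mu-\kappa\Leb)^++\rho .
\end{equation}
The projection of $(\mu-\kappa\Leb)^+$ on $\R$ is $(D_xz_i(u_o)-\kappa\Leb)^+$. Integrate~\eqref{eq:plus} against $\psi(\cdot-y)$ and replace $X(x,z)$ by $x+\lambda_i(0)$, at the cost $\OO AV$. This proves the first estimate. The second follows in the same way from $(D_xz_i(u(1)))^+\le a_iX_\#\mu^++\rho$.
\end{proof}

\subsection{The Variation of the Entropy}

\begin{proof}[Proof of Lemma~\ref{lem:cubic}]
Take a trapezoid $\T$ whose top contains $\bar I$ in its interior and whose base is interior to $I^*$. Its sides, and all segments below, are taken in general position with respect to the fronts. Let $N=N_{I^*}(u_o)$, so that $N=\OO V$; note also that $A=\OO V$. Set
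\[
\Pi=\sum|\sigma'\sigma''|\,(|\sigma'|+|\sigma''|),
\]
the sum being over the interactions in $\T$ between two fronts of the same family. This family is $1$ or $3$, since the $2$-fronts are vertical.

Let $i\in\{1,3\}$ and $j=4-i$. Let $J_k\subset\T$ be finitely many non overlapping segments on one line, which is horizontal, vertical, or a lateral side of $\T$. Call $\Sigma_k$ their $i$-strips, with inputs $m_k$ and widths $W_k$. Define
\[
B=\sup\big\|(m_k-|J_k|)^+\big\|_3 ,
\]
the supremum being over $i$ and over all such families. Since $\sum_km_k=\OO V$, we have $B=\OO V$ and, uniformly over all families,
\begin{equation}\label{eq:min}
\big\|\min\{m_k,\OO h\}\big\|_3=o(1).
\end{equation}

\emph{Step 1: the widths.} Above the lower endpoint of $J_k$, the sections of $\Sigma_k$ have length $\OO|J_k|$. Below it, their length varies at a rate bounded by $\OO(m_k+h)$ plus a multiple of the size of the other fronts in the section. By~\eqref{eq:transv}, the latter contribute $\OO VW_k$, which is absorbed. Thus
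\begin{equation}\label{eq:W}
W_k\le\OO(|J_k|+m_k+h).
\end{equation}

\emph{Step 2: the births at positive times.} Let $m_k'$ be their part of $m_k$. We claim that
\begin{equation}\label{eq:mprime}
m_k'\le\OO\big(V(m_k+W_k)+h\big)+\zeta_k,\qquad
\|\zeta_k\|_3\le\OO(VB+\Pi)+o(1).
\end{equation}
There are four contributions.

(i) Crossings of an $i$-front of $\Sigma_k$ with a front of another family contribute $\OO Vm_k$, by~\eqref{eq:int} and~\eqref{eq:pairs}.

(ii) Interactions within one family contribute $\OO\Pi$ to all strips together.

(iii) Where $w^h$ is constant, a time step is the Galilean shift $v\mapsto v+h\alpha w^h$ at fixed $(\tau,s)$, followed by the addition of a constant vector of size $\OO h^2$. The shift maps each wave into a wave of the same family. It preserves the size of a $2$-wave, and multiplies the other sizes by $1+\OO hV$. So these steps contribute $\OO Vm_k$, apart from births whose total over $\T$ is $\OO h$. Since $|\partial_xw|\le\OO V$, the jumps of $w^h$ contribute $\OO(VW_k+h)$.

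(iv) There remain the reflections of $j$-fronts on $2$-fronts. Let $s_y$ be the total modulus of the $2$-births in $\T$ on the line $x=y$, so that $\sum_ys_y=\OO V$. The reflections on this line contribute at most $\OO s_yF_{y,k}$ to $m_k'$, where
\[
F_{y,k}=\sum_{\mathsf p}\vartheta_{\mathsf p,k}\,|\sigma_{\mathsf p}| .
\]
Here $\sigma_{\mathsf p}$ is the size of the $j$-front that hits the line at the vertex $\mathsf p$, and $\vartheta_{\mathsf p,k}$ is the fraction of the reflected wave that belongs to $\Sigma_k$. We have $\sum_k\vartheta_{\mathsf p,k}\le1$, and $\vartheta_{\mathsf p,k}=0$ unless $\mathsf p$ lies in $T_{y,k}=\bar\Sigma_k\cap\{x=y\}$. Since $\lambda_i$ is bounded away from $0$, the $T_{y,k}$ are non overlapping segments of length $\OO W_k$. We show that
\[
\big\|(F_{y,k}-|T_{y,k}|)^+\big\|_3\le B\qquad\text{for each }y.
\]
The left hand side is convex in $\vartheta$, so we may assume that each $\mathsf p$ is assigned entirely to at most one $k$. Then the fronts assigned to different $k$ cross a vertical line, close to $x=y$, in disjoint segments whose lengths exceed $|T_{y,k}|$ by as little as we wish. Their total size is at most the input of the corresponding $j$-strip, and the bound follows from the definition of $B$. By Minkowski's inequality in the sum over $y$, the reflections contribute $\OO VW_k$, plus a sequence of norm $\OO VB$.

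This proves~\eqref{eq:mprime}.

\emph{Step 3: bounds on $B$ and $\Pi$.} A jump across which $z_1$ and $z_3$ are continuous is a $2$-wave. So the initial $i$-births are bounded by $\mathcal O(1)$ times the jumps of $z_1$ and $z_3$. By sublinearity, mollification does not increase the functional $N$. Hence the initial $1$-fronts and $3$-fronts on the base of $\Sigma_k$ have total size at most
\begin{equation}\label{eq:init}
\OO(KW_k+n_k+h),\qquad\text{with }\|n_k\|_3\le N .
\end{equation}
Add~\eqref{eq:init} to~\eqref{eq:mprime} and use~\eqref{eq:W}. If $K$ and $V$ are small, we get
\[
m_k\le|J_k|+\OO(n_k+\zeta_k+h).
\]
This fixes $K$. By~\eqref{eq:min}, $B\le\OO(N+VB+\Pi)+o(1)$.

Next, divide the top and the lateral sides of $\T$ into segments of length at most $h$. For each $i\in\{1,3\}$ their strips cover $\T$. Call $\hat m_k$ the inputs of all these strips; by~\eqref{eq:min}, $\sum\hat m_k^3\le\OO B^3+o(1)$. Two $i$-fronts that interact lie in the same strip, and the sum of their sizes is at most its input. By~\eqref{eq:pairs}, $\Pi\le\sum\hat m_k^3$. Since $B^3\le\OO V^2B$, we conclude that
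\begin{equation}\label{eq:BPi}
B\le\OO N+o(1),\qquad\Pi\le\sum_k\hat m_k^3\le\OO N^3+o(1).
\end{equation}

\emph{Step 4: proof of~\eqref{eq:rho}.} By the regularity of $\rho$, it is enough to consider a fixed family of disjoint intervals $J_k$ on the top of $\T$, and to bound the increments of the primitives of $R$ and $R'$ over a fixed partition of each $J_k$.

Consider the strip of one interval of such a partition, with input $m$, of which $m'$ at positive times, and width $W$. Let $\tilde m(t)$ be the total size of the $j$-fronts in its section at time $t$. The sum of the $i$-sizes in the section varies by at most $m'$. Since $z_i$ does not jump across $2$-fronts, \eqref{eq:jump} gives
\[
|\Delta z_i(1)-\Delta z_i(0)|\le m'+\OO V\big(m+\tilde m(0)+\tilde m(1)\big)+o(1).
\]
Moreover, $\Delta\lambda_i(t)$ differs from the sum of the $i$-sizes by $\OO Vm$, plus a multiple of the size of the other fronts in the section. By~\eqref{eq:transv}, the change in the length of the section differs from $\Delta z_i(0)$ by at most
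\[
m'+\OO V\big(m+\tilde m(0)+W\big)+o(1).
\]
Apply~\eqref{eq:W} to each of these strips and sum over the partition of $J_k$. The increments add up to at most
\[
2m_k'+\OO V\big(|J_k|+m_k+\tilde m_k(0)+\tilde m_k(1)\big)+o(1).
\]
By the definition of $B$ and by~\eqref{eq:W}, \eqref{eq:init}, \eqref{eq:BPi}, each of $m_k$, $W_k$, $\tilde m_k(0)$, $\tilde m_k(1)$ is at most $\OO|J_k|$ plus a sequence of norm $\OO N+o(1)$. By~\eqref{eq:mprime}, and since $N^3\le\OO VN$, the whole expression is at most $\OO V|J_k|$ plus a sequence of norm $\OO VN+o(1)$. Letting $h\to0$ proves~\eqref{eq:rho}.

\emph{Step 5: proof of~\eqref{eq:s}.} The size of a $2$-front is the jump of $s$ across it. Across a $1$-wave or a $3$-wave of size $\sigma$, the jump of $s$ is $(\min\{\sigma,0\})^3$ times a smooth function of $\sigma$ and of the left state. When such a wave crosses a front of another family, of size $\sigma'$, its size changes by $\OO|\sigma\sigma'|$ and its left state by $\OO|\sigma'|$. A reflected wave, if any, has size $\OO|\sigma\sigma'|$.

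The total jump of $s$ is the same before and after an interaction. Hence the $2$-birth at a crossing is at most $\OO|\sigma|^3|\sigma'|$, summed over the incoming waves $\sigma$ of the families $1$ and $3$. By~\eqref{eq:pairs}, these births add up to $\OO V\sum\hat m_k^3$. Those at interactions within one family add up to $\OO\Pi$. Those at the time steps add up to $\OO h$, by~(iii) and because $Ds\cdot(0,1,v)=0$.

Since the $2$-fronts do not move, the variation of $s(u^h(t))-s(u^h(0))$ on the top of $\T$ is bounded by these births, plus the jumps of $s$ across the other fronts at the times $0$ and $t$. These jumps add up to $\OO\sum\hat m_k^3+o(1)$. Now~\eqref{eq:s} follows from~\eqref{eq:BPi} by lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Fix $y$, choose $\beta>0$ with $e^{\beta\hat\lambda}=1+K/3$, and let $\varpi(x)=e^{-\beta|x-y|}$. Define
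\[
[\nu]=\sup\big\|\big(\inf\nolimits_{J_k}\varpi\big)\big(\nu(J_k)\big)^+\big\|_3
\]
over finite families of disjoint intervals of $\R$, or of disjoint arcs if $\nu$ is a measure on $\Gamma_i$. The map $X$ is monotone and moves abscissas by at most $\hat\lambda$. The preimage of an interval is an arc, and each arc is the union of such a preimage and of parts of at most two fibers $X^{-1}(x)$. Therefore
\begin{align}
[X_\#\nu]&\le(1+K/3)\,[\nu],\label{eq:fw}\\
[\nu]&\le(1+K/3)\Big([X_\#\nu]+2\,\big\|\varpi(x)\,\nu^+(X^{-1}(x))\big\|_3\Big),\label{eq:bw}
\end{align}
the last norm being taken over $x\in\R$.

Let $\theta\in\,]0,K]$ be a constant to be chosen. For a measure $\nu$, set
\[
\nu^\sharp=(\nu-2K\Leb)^+-\theta\Leb,\qquad\nu^\flat=-\nu-K\Leb .
\]
With $\mu_i(t)=D_xz_i(u(t))$, define
\begin{gather*}
N^\sharp(t)=\sum_{i=1,3}[\mu_i(t)^\sharp],\qquad
N^\flat(t)=\sum_{i=1,3}[\mu_i(t)^\flat],\qquad N=N^\sharp+N^\flat,\\
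\mathcal J(t)=\sum_{i=1,3}\big\|\varpi(x)\,\mu_i(t)(\{x\})\big\|_3 .
\end{gather*}
Clearly $N(t)=\OO\bar V$. From $|\nu|=2\nu^+-\nu$ we get $|\nu|-7K\Leb\le2\nu^\sharp+\nu^\flat$. The intervals $[l,l+2]^*$, $l\in\mathbb Z$, have bounded overlap, so that
\begin{equation}\label{eq:locglob}
\sum_l\varpi(l)^3\,N_{[l,l+2]^*}(u(t))^3\le\OO N(t)^3 .
\end{equation}

Consider a time interval $[t,t+1]\subseteq[0,T]$, a family $i\in\{1,3\}$, and the corresponding $\mu,X,\rho$. By~\eqref{eq:rho}, $\rho(J)\le\OO\bar V|J|$ if $|J|\ge1$, while shorter intervals lie in some $[l,l+2]$. Hence, by~\eqref{eq:rho} and~\eqref{eq:locglob}, there is $c_1=\mathcal O(1)$ such that
\[
\rho_o=\rho-c_1\bar V\Leb\qquad\text{satisfies}\qquad[\rho_o]\le\OO\bar VN(t).
\]
In the next two steps, the constants $\mathcal O(1)$ do not depend on $\theta$.

\emph{Step 1: rarefactions.} Let $\theta'=\theta-2c_1\bar V$. For small $\bar V$ we have $\theta'(1-K)\ge\theta(1-2K)$. Since $\Leb+\mu=(1-K)\Leb-\mu^\flat$, the second identity in~\eqref{eq:push} gives
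\[
-\theta'\Leb\le X_\#\big(\theta'\mu^\flat-\theta(1-2K)\Leb\big)+\rho .
\]
Adding~\eqref{eq:plus} with $\kappa=2K$, we find
\[
\mu_i(t+1)^\sharp\le X_\#\big((1-2K)\mu^\sharp+\theta'\mu^\flat\big)+2\rho_o .
\]
The functionals $[\mu^\sharp]$ and $[\mu^\flat]$ are unchanged by the projection from $\Gamma_i$ to $\R$. Indeed, by convexity nothing is gained by dividing a vertical segment among several arcs. So~\eqref{eq:fw} yields
\begin{equation}\label{eq:sharp}
N^\sharp(t+1)\le(1-K)\,N^\sharp(t)+2\theta\,N^\flat(t)+\OO\bar VN(t).
\end{equation}

\emph{Step 2: compressions.} Let $K'=K+c_1\bar V$, with $\bar V$ so small that $c_1\bar V\le K^2$. By~\eqref{eq:push},
\[
\mu_i(t+1)^\flat+\rho_o\ge X_\#\big(-(1+K')\mu-K'\Leb\big)\ge(1+K')\,X_\#\mu^\flat ,
\]
whence $(1+K)[X_\#\mu^\flat]\le[\mu_i(t+1)^\flat]+[\rho_o]$. To use~\eqref{eq:bw}, we estimate $\mu$ on a fiber $\mathcal C=X^{-1}(x)$. Evaluating both identities~\eqref{eq:push} on $\{x\}$, we see that $|\mu(\mathcal C)|$ and $\Leb(\mathcal C)$ are at most $|\mu_i(t+1)(\{x\})|+\rho_o(\{x\})$. On the other hand,
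\[
(\mu^\flat)^+(\mathcal C)\le\mu^+(\mathcal C)-\mu(\mathcal C)\le\mu^\sharp(\mathcal C)+3K\Leb(\mathcal C)+|\mu(\mathcal C)| .
\]
The fibers are disjoint arcs, and $(1+K/3)/(1+K)\le1-K/2$. Thus~\eqref{eq:bw} gives
\begin{equation}\label{eq:flat}
N^\flat(t)\le\Big(1-\frac K2\Big)N^\flat(t+1)+\OO\big(N^\sharp(t)+\mathcal J(t+1)+\bar VN(t)\big).
\end{equation}

\emph{Step 3: summation in time.} By~\eqref{eq:s} we may assume $T\ge2$. Let $t_0\in[0,1]$ and $t_m=t_0+m$ for $m=0,\dots,\bar m$, with $T-1<t_{\bar m}\le T$. Take the norm $\|\cdot\|_3$ of~\eqref{eq:sharp} and~\eqref{eq:flat} along these times. The terms $N^\sharp(t_0)$ and $N^\flat(t_{\bar m})$ are $\OO\bar V$, so that
\begin{align*}
K\,\|N^\sharp\|_3&\le2\theta\,\|N^\flat\|_3+\OO\bar V\big(1+\|N\|_3\big),\\
K\,\|N^\flat\|_3&\le\OO\big(\|N^\sharp\|_3+\|\mathcal J\|_3\big)+\OO\bar V\big(1+\|N\|_3\big).
\end{align*}
Choose $\theta$ small with respect to $K^2$, and then $\bar V$ small. We obtain
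\begin{equation}\label{eq:sum}
\sum_mN(t_m)^3\le\OO\Big(\bar V^3+\sum_m\mathcal J(t_m)^3\Big).
\end{equation}

The function $-s$ is a convex entropy with zero flux, and $Ds\cdot G=0$. Hence $\partial_ts$ is a positive measure. Since $u$ is locally BV in $(t,x)$, for a.e.\ $t$ the jumps of $u(t)$ are the section of the jump set of $u$ and satisfy the Rankine--Hugoniot conditions. Those where $z_1$ or $z_3$ jumps are shocks of the families $1$ or $3$. Their speed is bounded away from $0$, and the jump of $s$ is comparable to the cube of their size. Therefore
\begin{align*}
\int_0^T\mathcal J(t)^3\,dt&\le\OO\int_{\R}\varpi^3\,\big(s(T)-s(0)\big)\,dx\\
&\le\OO\big(\|u(0)\|_{\ul}+\|u(T)\|_{\ul}\big).
\end{align*}
By averaging, $t_0$ can be chosen so that $\sum_m\mathcal J(t_m)^3\le\int_0^T\mathcal J^3\,dt$. Finally, apply~\eqref{eq:s} on $[0,t_0]$, on each $[t_m,t_{m+1}]$ and on $[t_{\bar m},T]$. By~\eqref{eq:locglob} and~\eqref{eq:sum}, the sum of these estimates is the desired bound.
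\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
We choose first $\alpha$, then $\delta$, then $\eps\le\delta^4$, each sufficiently small, and we prove the bound $\|u(t)\|_*\le\OO\delta$ for~\eqref{eq:resc}. Consider the conditions
\begin{equation}\label{eq:inv}
E_i^\kappa(u)\le\frac{\delta^2}{\kappa}\quad\big(i\in\I,\ 0<\kappa\le\tfrac12\big),\qquad
E_i^0(u)\le\delta^{3/2}\quad(i\notin\I).
\end{equation}
They hold at $t=0$. Assume that they hold at the integer times $0,\dots,m$, with $m\le T$, and let $u_o=u(m)$. The identity $|\nu|=2\nu^+-\nu$ and an integration by parts against $\psi$ give, for all $i$, $y$ and $\kappa\ge0$,
\[
\tv\big(z_i(u_o);[y,y+1]\big)\le2E_i^\kappa(u_o)+\OO\big(\kappa+\|u_o\|_{\ul}\big).
\]
We take $\kappa=\delta$ if $i\in\I$, and $\kappa=0$ otherwise. Next, if $0<x-x'<\delta^2$, then
\[
z_i(u_o(x))-z_i(u_o(x'))\le E_i^{1/2}(u_o)+\delta^2 .
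\]
Averaging in $x'$, or in $x$, we get $\|z_i(u_o)\|_{L^\infty}\le E_i^{1/2}(u_o)+\delta^2+\OO\eps\delta^{-2}$. Altogether,
\[
V=\OO\delta,\qquad V'+\|u_o\|_{L^\infty}=\OO\delta^{3/2}.
\]
The same holds at the earlier integer times. By Proposition~\ref{prop:loc}, the solution is defined on $[0,m+1]$, where $\|u(t)\|_*\le\OO\delta$ and $\|u(t)\|_{\ul}\le\OO\eps$.

Now use the last inequality in~\textbf{(G)} with $\theta=\delta^2$. For small $\eps$ it gives $\omega=\OO\delta^3$, hence $A=\OO\delta^{3/2}$ and
\[
\Err_i=\OO(\alpha+\delta^{1/2})\,\delta^2\quad(i\in\I),\qquad\Err_i=\OO\delta^2\quad(i\notin\I).
\]
If $i\in\I$, Lemma~\ref{lem:excess} yields, for $\alpha$ and $\delta$ small,
\[
E_i^\kappa(u(m+1))\le(1-\kappa)\frac{\delta^2}\kappa+\OO(\alpha+\delta^{1/2})\,\delta^2\le\frac{\delta^2}\kappa .
\]
If $i\notin\I$ and~\textbf{(D)} holds, then $a_i<1$ and, for $\delta$ small with respect to $\alpha^2$,
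\[
E_i^0(u(m+1))\le a_i\,\delta^{3/2}+\OO\delta^2\le\delta^{3/2}.
\]
If~\textbf{(L)} holds, Proposition~\ref{prop:entropy} on $[0,m+1]$ gives
\[
E_2^0(u(m+1))\le\OO(\delta^3+\eps)\le\delta^{3/2}.
\]
So~\eqref{eq:inv} holds at time $m+1$, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u_o\in(L^1\cap BV)(\X)$ with $\|u_o\|_{L^2}+\|u_o\|_*\le\eps$. As long as the solution stays small, Proposition~\ref{prop:loc} can be iterated. It gives the first estimate in~(3). Comparing the solution with $0$ and with its own translates, we see that it stays in $(L^1\cap BV)(\X)$ and satisfies the second estimate.

The entropy inequality for $\eta$, integrated over $[0,t]\times\X$, and~\textbf{(E)} show that $\|u(t)\|_{L^2}\le C'\eps$, with $C'$ independent of $t$. A similar bound follows for $\|u(t)\|_{\ul}$. If $\eps$ is small, Theorem~\ref{thm:cont} then gives $\|u(t)\|_{L^2}+\|u(t)\|_*\le\delta$ on the whole interval of existence. Thus Proposition~\ref{prop:loc} can always be applied once more, and the solution is global. Let $\mathcal D$ be the union of these orbits. By uniqueness, they define a semigroup on $\mathcal D$ with the properties (1)--(3).
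\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:EP}]
Let $\bar p$ and $\bar\vartheta$ be the pressure and the temperature of the state at rest. Up to a constant, take $\eta=e+v^2/2+\bar p\,\tau-\bar\vartheta s$. Then $D\eta(u)G(u)=vH$. So~\textbf{(E)} follows if we find a field energy $\mathcal P$ such that
\[
0\le\mathcal P\le C\|\tau-1\|_{L^2}^2,\qquad\frac{d}{dt}\mathcal P=-\int_{\X}vH\,dx .
\]

In case~(b), $H=Q*(\tau-1)$ with $Q(x)=(x/\Lambda-1/2)\,\chi_{[0,\Lambda]}(x)$. Since $Q\in BV$, both~\textbf{(G)} and~\textbf{(L)} hold. Moreover $\partial_tH=\langle v\rangle-v$, and we take $\mathcal P=\frac12\int H^2\,dx$.

In case~(a), the linearization at $\tau=1$ of the ordinary differential system for $(\phi,H)$ has eigenvalues $\pm1$, so its Green function is bounded by $Ce^{-|x|}$. If $\|\tau-1\|_{L^\infty}$ is small, the contraction principle gives a unique small bounded solution. Summing the Neumann series,
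\[
|\phi-\tilde\phi|+|H-\tilde H|\le C\,e^{-|\cdot|/2}*|\tau-\tilde\tau| .
\]
Together with $|\partial_xH|\le C(|\tau-1|+|\phi|)$, this proves~\textbf{(G)} and~\textbf{(L)}. The potential $\phi$ is a critical point of
\[
\phi\longmapsto\int_{\X}\Big(\phi-\frac{(\partial_x\phi)^2}{2\tau}-\tau\,(\exp\phi-1)\Big)dx .
\]
Let $\mathcal P$ be the critical value. An integration by parts gives
\[
\mathcal P=\int_{\X}\tau\,\Big(\tfrac12H^2+(\phi-1)\exp\phi+1\Big)dx,
\]
so $\mathcal P$ satisfies the required bounds. By criticality, its variational derivative with respect to $\tau$ is $\Xi=H^2/2+1-\exp\phi$, and the equations give $\partial_x\Xi=H$. The map $\tau\mapsto\Xi$ is Lipschitz from $L^1$ to $L^\infty$, and $t\mapsto\tau(t)$ is Lipschitz in $L^1$ with $\partial_t\tau=\partial_xv$. Hence $\frac d{dt}\mathcal P=-\int v\,\partial_x\Xi\,dx=-\int vH\,dx$.
\end{proof}

{\small
\begin{thebibliography}{99}

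\bibitem{AG} D.~Amadori and G.~Guerra. Uniqueness and continuous dependence for systems of balance laws with dissipation. \emph{Nonlinear Anal.}, 49:987--1014, 2002.

\bibitem{B} A.~Bressan. \emph{Hyperbolic Systems of Conservation Laws}. Oxford University Press, 2000.

\bibitem{BC} A.~Bressan and R.~M. Colombo. Decay of positive waves in nonlinear systems of conservation laws. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, 26:133--160, 1998.

\bibitem{BY} A.~Bressan and T.~Yang. A sharp decay estimate for positive nonlinear waves. \emph{SIAM J. Math. Anal.}, 36:659--677, 2004.

\bibitem{CZ} G.~Chen and Y.~Zeng. BV solutions to a hyperbolic system of balance laws with logistic growth. arXiv:2309.03129.

\bibitem{CG1} R.~M. Colombo and G.~Guerra. Hyperbolic balance laws with a non local source. \emph{Comm. Partial Differential Equations}, 32:1917--1939, 2007. arXiv:0704.2031.

\bibitem{CG2} R.~M. Colombo and G.~Guerra. Hyperbolic balance laws with a dissipative non local source. \emph{Commun. Pure Appl. Anal.}, 7:1077--1090, 2008. arXiv:0712.1555.

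\bibitem{CP} S.~Cordier and Y.-J. Peng. Syst\`eme Euler--Poisson non lin\'eaire. Existence globale de solutions faibles entropiques. \emph{RAIRO Mod\'el. Math. Anal. Num\'er.}, 32:1--23, 1998.

\bibitem{D06} C.~M. Dafermos. Hyperbolic systems of balance laws with weak dissipation. \emph{J. Hyperbolic Differ. Equ.}, 3:505--527, 2006.

\bibitem{D16} C.~M. Dafermos. BV solutions for hyperbolic balance laws with periodic initial data. \emph{Bull. Inst. Math. Acad. Sin. (N.S.)}, 11:131--144, 2016.

\bibitem{Dbook} C.~M. Dafermos. \emph{Hyperbolic Conservation Laws in Continuum Physics}. Springer, fourth edition, 2016.

\bibitem{DH} C.~M. Dafermos and L.~Hsiao. Hyperbolic systems of balance laws with inhomogeneity and dissipation. \emph{Indiana Univ. Math. J.}, 31:471--491, 1982.

\bibitem{GL} J.~Glimm and P.~D. Lax. \emph{Decay of Solutions of Systems of Nonlinear Hyperbolic Conservation Laws}. Mem. Amer. Math. Soc. 101, 1970.

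\bibitem{GG} P.~Goatin and L.~Gosse. Decay of positive waves for $n\times n$ hyperbolic systems of balance laws. \emph{Proc. Amer. Math. Soc.}, 132:1627--1637, 2004.

\bibitem{GHZ} Y.~Guo, L.~Han, and J.~Zhang. Absence of shocks for one dimensional Euler--Poisson system. \emph{Arch. Ration. Mech. Anal.}, 223:1057--1121, 2017.

\bibitem{Liu} T.-P. Liu. The deterministic version of the Glimm scheme. \emph{Comm. Math. Phys.}, 57:135--148, 1977.

\bibitem{MR} A.~Majda and R.~Rosales. Resonantly interacting weakly nonlinear hyperbolic waves. I. A single space variable. \emph{Stud. Appl. Math.}, 71:149--179, 1984.

\bibitem{MN} P.~Marcati and R.~Natalini. Weak solutions to a hydrodynamic model for semiconductors: the Cauchy problem. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 125:115--131, 1995.

\bibitem{PRV} F.~Poupaud, M.~Rascle, and J.-P. Vila. Global solutions to the isothermal Euler--Poisson system with arbitrarily large data. \emph{J. Differential Equations}, 123:93--121, 1995.

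\bibitem{QX1} P.~Qu and Z.~Xin. Long time existence of entropy solutions to the one-dimensional non-isentropic Euler equations with periodic initial data. \emph{Arch. Ration. Mech. Anal.}, 216:221--259, 2015.

\bibitem{QX2} P.~Qu and Z.~Xin. Global entropy solutions to weakly nonlinear gas dynamics. arXiv:1606.00555.

\bibitem{TY} B.~Temple and R.~Young. The large time stability of sound waves. \emph{Comm. Math. Phys.}, 179:417--466, 1996.

\end{thebibliography}
}

\end{document}
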